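\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Mot}{\mathcal{M}}
\newcommand{\tnu}{\widetilde{\nu}}
\newcommand{\Ab}{\overline{A}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Br}{Br}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}

\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

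\begin{document}
\title{Local rings satisfy the Milnor conjecture on quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Milnor conjecture on quadratic forms for every commutative local ring, including those in which $2$ is not invertible. We also show that the Arason--Pfister Hauptsatz holds for quadratic forms over every semilocal ring, and that quaternion algebras generate the $2$-torsion of the Brauer group of every local ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative ring. A {\it bilinear space} over $R$ is a finitely generated projective $R$-module $M$ with a symmetric bilinear form which identifies $M$ with its dual. A {\it quadratic space} is such a module with a quadratic form $q$ whose polar form
\[
b_q(v,w)=q(v+w)-q(v)-q(w)
\]
makes it a bilinear space. The {\it Witt group} $W_q(R)$ is the Grothendieck group of quadratic spaces modulo the hyperbolic ones. The tensor product of a bilinear space and a quadratic space is a quadratic space.

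\begin{defn}
For $n\ge1$, let $I_q^n(R)\subseteq W_q(R)$ be the subgroup generated by the products $b_1\otimes\cdots\otimes b_{n-1}\otimes q$, where the $b_i$ are bilinear spaces, $q$ is a quadratic space, and all $n$ factors have even rank. If $a\in R$ and $1+4a\in R^{\times}$, then $N_a=x^2+xy-ay^2$ is a quadratic space. For $u_2,\ldots,u_n\in R^{\times}$ we call
\[
\pi(a;u_2,\ldots,u_n)=\langle 1,-u_2\rangle\otimes\cdots\otimes\langle 1,-u_n\rangle\otimes N_a
\]
an {\it $n$-fold Pfister form}. Its class lies in $I_q^n(R)$.
\end{defn}

We will determine the quotients of this filtration when $R$ is local. They are described by the following cohomology groups.

\begin{defn}
Let $H^i(R,\Z/2(r))$ denote the mod $2$ syntomic cohomology of the scheme $\Spec(R)$ in the sense of Bhatt--Lurie \cite[Section 8.4]{BL}. For $r=0$ it is $H^i_{\et}(R,\Z/2)$, and for $r=1$ it is $H^i_{\mathrm{fppf}}(R,\mu_2)$. For $a$ as above, let $\chi_a\in H^1(R,\Z/2(0))$ be the class of the \'etale algebra $R[x]/(x^2+x-a)$. For $u\in R^{\times}$, let $(u)\in H^1(R,\Z/2(1))$ be its Kummer class. We set
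\[
[a;u_2,\ldots,u_n]=\chi_a\cup(u_2)\cup\cdots\cup(u_n)\in H^n(R,\Z/2(n-1)).
\]
\end{defn}

Our principal theorem reads as follows. Local and semilocal rings are not assumed to be Noetherian.

\begin{thm}\label{thm:milnor}
Let $R$ be a local ring and let $n\ge1$. There is a unique isomorphism
\[
e_n\colon I_q^n(R)/I_q^{n+1}(R)\longrightarrow H^n(R,\Z/2(n-1))
\]
which sends every Pfister form $\pi(a;u_2,\ldots,u_n)$ to $[a;u_2,\ldots,u_n]$. Both groups are generated by these elements.
\end{thm}

\begin{rem}
If $2\in R^{\times}$, then the target is $H^n_{\et}(R,\Z/2)$ and the theorem is due to Jacobson \cite{Ja}. If $R$ is a field of characteristic $2$, then the target is $H^1_{\et}(R,\Omega^{n-1}_{\log})$ and the theorem is due to Kato \cite{Ka1}. The new case is that of an arbitrary local ring with residue characteristic $2$. Such a ring may have mixed characteristic, it may be singular or non-reduced, and its residue field may be $\F_2$.
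\end{rem}

Neither side of Theorem \ref{thm:milnor} changes when $R$ is replaced by a ring $P$ which maps onto $R$ with henselian kernel. One can choose $P$ to be a union of local rings $A$ of smooth schemes over $\Z$. This reduction goes back to Gabber and Hoobler, see \cite{Ho}, and it is also used in \cite{Ke1} and \cite{Ja}. The fraction field $K$ of such a ring $A$ has characteristic zero, even when $2=0$ in $R$. Hence both sides can be compared with $k_n(K)=K^M_n(K)/2$, and the problem is to show that they give the same subgroup.

The elements of $k_n(K)$ which arise in this way are {\it integral} in the sense of Definition \ref{def:integral}. This means that they are unramified at the height one primes not containing $2$, and that they satisfy a stronger condition at the prime $2A$. The heart of the paper is the following purity statement, which we prove in Section \ref{section:symbols}.

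\begin{thm}\label{thm:symbols_intro}
Let $A$ be a local ring of a smooth scheme over $\Z$, with fraction field $K$. Then every integral element of $k_n(K)$ is a sum of symbols
\[
\{1+4a,u_2,\ldots,u_n\},\qquad a\in A,\quad 1+4a,u_2,\ldots,u_n\in A^{\times}.
\]
\end{thm}

Together with an argument on signatures, this shows that the filtration on $W_q(A)$ is induced by the powers $I^n(K)$ of the fundamental ideal of the Witt ring $W(K)$. For general rings we get the following comparison with fields.

\begin{thm}\label{thm:embedding}
Let $R$ be a connected semilocal ring. There are a field $K$ of characteristic zero and an injective homomorphism $\iota\colon W_q(R)\to W(K)$ which maps $I^n_q(R)$ into $I^n(K)$ for every $n\ge1$. If $R$ is local, then $I_q^n(R)=\iota^{-1}(I^n(K))$.
\end{thm}

The map $\iota$ is not induced by a ring homomorphism from $R$ to $K$. Its construction also yields the Hauptsatz.

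\begin{thm}\label{thm:hauptsatz}
Let $R$ be a semilocal ring. If a quadratic space over $R$ has rank less than $2^n$ at every prime and its class lies in $I^n_q(R)$, then it is hyperbolic. In particular, $\bigcap_{n\ge1}I_q^n(R)=0$.
\end{thm}

Thus over every local ring the parity of the rank and the successive invariants $e_1,e_2,\ldots$ detect all elements of the Witt group.

\medskip

These questions have their origin in Milnor's paper \cite{Mi}. For a field $F$ of characteristic different from $2$, he asked whether the powers of $I(F)$ have trivial intersection, and whether their successive quotients agree with mod $2$ Milnor $K$-theory and Galois cohomology. Arason and Pfister \cite{AP} answered the first question by proving their Hauptsatz. The second was answered by Voevodsky \cite{Vo} and Orlov--Vishik--Voevodsky \cite{OVV}. For fields of characteristic $2$ the corresponding results are due to Baeza \cite{Ba1} and Kato \cite{Ka1}.

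Much of the algebraic theory of quadratic forms was extended to semilocal rings in the 1970s without assuming that $2$ is a unit, see \cite{Ba2}. The proofs of the theorems above use function fields of quadrics and do not carry over in this way. Later progress came from the Gersten conjecture. Kerz \cite{Ke1} proved the Milnor conjecture for local rings containing an infinite field of characteristic different from $2$, and Jacobson \cite{Ja} treated all local rings containing $1/2$. Gille \cite{Gi} extended further parts of the theory over fields to semilocal rings containing a field of characteristic different from $2$. A Hauptsatz for special groups is announced in the preprint \cite{RRM}. We do not use it, and that framework does not cover quadratic forms when $2$ is not a unit. To our knowledge, Theorems \ref{thm:milnor} and \ref{thm:hauptsatz} were open for general local rings of residue characteristic $2$.

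For $n=2$, Theorem \ref{thm:milnor} extends Merkurjev's theorem \cite{Me} to all local rings. For earlier extensions to rings in which $2$ is invertible, see \cite{Ho} and \cite{Ja}.

\begin{thm}\label{thm:brauer}
Let $R$ be a local ring. Then $I_q^2(R)/I_q^3(R)$ is isomorphic to the $2$-torsion subgroup of $\Br(R)$, and this subgroup is generated by the classes of quaternion algebras.
\end{thm}

\begin{rem}
We prove Theorem \ref{thm:milnor} only for local rings, because the purity theorems quoted in Section \ref{section:purity} are stated for local rings. We make no claim about the Witt ring of bilinear spaces when $2$ is not a unit.
\end{rem}

\subsection*{Contents}
Section \ref{section:henselian} contains the reduction to rings which are essentially smooth over $\Z$. In Section \ref{section:fields} we collect the theorems on fields which we need and apply them to complete discrete valuation rings. Section \ref{section:purity} recalls purity for Milnor $K$-theory and derives a statement on norms, which takes care of small residue fields. Theorem \ref{thm:symbols_intro} is proved in Section \ref{section:symbols}. We apply it to Witt groups in Section \ref{section:witt} and to syntomic cohomology in Section \ref{section:syntomic}. The remaining theorems of this introduction are deduced in Section \ref{section:main}. Appendix \ref{app:signatures} supplies the result on signatures needed in Section \ref{section:witt}.


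\section{Quadratic spaces over henselian pairs and essentially smooth rings}\label{section:henselian}

We begin by replacing a semilocal ring with a ring which has the same quadratic spaces and is a union of regular rings. Recall that finitely generated projective modules over a connected semilocal ring are free.

\begin{lemma}\label{lemma:henselian}
Let $(P,J)$ be a henselian pair such that $R=P/J$ is connected and semilocal. Then reduction modulo $J$ is a bijection on isometry classes of quadratic spaces. It induces an isomorphism $W_q(P)\to W_q(R)$ which maps $I_q^n(P)$ onto $I^n_q(R)$ for every $n\ge1$. Every Pfister form over $R$ lifts to a Pfister form over $P$.
\end{lemma}
\begin{proof}
Since $J$ lies in the Jacobson radical, $P$ is connected and semilocal, and every lift of a unit is a unit. Hence bilinear spaces, quadratic spaces and Pfister forms over $R$ can be lifted by lifting their coefficients.

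Let $q$ and $q'$ be quadratic spaces on $P^r$. Consider the morphism $g\mapsto q\circ g$ from $\mathrm{GL}_r$ to the affine space of quadratic forms in $r$ variables over $P$. Its differential at $g$ sends a matrix $X$ to the form $v\mapsto b_q(gv,Xv)$. As $X$ varies, $(v,w)\mapsto b_q(gv,Xw)$ runs through all bilinear forms, so the differential is surjective and the morphism is smooth. Its fibre over $q'$ is the scheme of isometries from $q'$ to $q$, which is therefore smooth and affine over $P$. Every $R$-point of such a scheme lifts to a $P$-point, because the pair is henselian \cite[Tags 07M7 and 09XI]{St}.

This proves the first assertion, and hence $W_q(P)\cong W_q(R)$. The generators of $I^n_q(P)$ reduce to generators of $I^n_q(R)$, and all the latter arise in this way.
\end{proof}

\begin{defn}
We call a semilocal domain {\it essentially smooth} if it is a localisation of a smooth $\Z$-algebra. Its fraction field has characteristic zero.
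\end{defn}

\begin{lemma}\label{lemma:presentation}
Let $R$ be a connected semilocal ring. There is a henselian pair $(P,J)$ with $P/J\cong R$ such that $P$ is a directed union of essentially smooth semilocal domains. If $R$ is local, then these domains can be taken to be local.
\end{lemma}
\begin{proof}
Choose a surjection $\Z[T]\to R$ from a polynomial ring on a set $T$, and let $(P,J)$ be the henselisation of $\Z[T]$ along the kernel. Then $P$ is connected and semilocal, and it is local if $R$ is. It is a filtered colimit of \'etale $\Z[T]$-algebras, and it is flat over each of them.

Let $E\subset P$ be a finite set. Every \'etale $\Z[T]$-algebra is defined over a polynomial ring in finitely many of the variables. So there are a finite set $T_0\subset T$, an \'etale $\Z[T_0]$-algebra $B$ and a flat homomorphism $B\to P$ whose image contains $E$. The ring $B$ is smooth over $\Z$, so it is a finite product of domains. As $P$ is connected, we may replace $B$ by one of the factors. Then $B\to P$ is injective by flatness.

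Let $A\subseteq P$ be the localisation of $B$ at $B\cap P^{\times}$. This set is the complement of the union of the contractions of the maximal ideals of $P$. Hence $A$ is an essentially smooth semilocal domain containing $E$, and it is local if $P$ is. Moreover $A^{\times}=A\cap P^{\times}$. Therefore any other subring constructed in this way contains $A$ as soon as it contains a finite set of generators of $B$. So these subrings form a directed family with union $P$.
\end{proof}

We will use the following case of the Grothendieck--Serre conjecture, which is contained in \cite[Theorem 9.1]{Ce}.

\begin{thm}[\v{C}esnavi\v{c}ius]\label{thm:GS}
Let $A$ be an essentially smooth semilocal domain with fraction field $K$, and let $G$ be a split reductive group over $A$. Then every $G$-torsor over $A$ which is trivial over $K$ is trivial. \qed
\end{thm}

\begin{cor}\label{cor:injective}
Let $P$ be a directed union of essentially smooth semilocal domains, and let $K$ be its fraction field. A quadratic space over $P$ which is hyperbolic over $K$ is hyperbolic. In particular, $W_q(P)\to W_q(K)$ is injective.
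\end{cor}
\begin{proof}
The space and a hyperbolic basis over $K$ involve only finitely many elements of $P$, so we may assume that $P$ is essentially smooth. The space corresponds to a torsor under the split group $\mathrm{O}_{2m}$. Consider the exact sequence
\[
1\to\mathrm{SO}_{2m}\to\mathrm{O}_{2m}\to\Z/2\to1
\]
given by the Dickson invariant. The induced $\Z/2$-torsor is trivial over $K$, and hence over the normal domain $P$. So our torsor is induced from an $\mathrm{SO}_{2m}$-torsor. The latter is trivial over $K$, since $\mathrm{O}_{2m}(K)\to\Z/2$ is surjective. Now Theorem \ref{thm:GS} applies.
\end{proof}


\section{Quadratic forms over fields and Kato's theorems in residue characteristic two}\label{section:fields}

\begin{notn}
For a field $F$ we write $k_n(F)=K_n^M(F)/2$. Symbols in $k_n(F)$ are symmetric in their entries. A discrete valuation on $F$ with residue field $\kappa$ has a residue map $\partial\colon k_n(F)\to k_{n-1}(\kappa)$. Given a uniformiser $\varpi$, the {\it specialisation map} $k_n(F)\to k_n(\kappa)$ is $\alpha\mapsto\partial(\{\varpi\}\cdot\alpha)$. It sends a symbol of units to the symbol of their residue classes.

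If $F$ has characteristic different from $2$, we identify $W_q(F)$ with the Witt ring $W(F)$ by writing $\sum a_ix_i^2$ as $\langle a_1,\ldots,a_r\rangle$. Then $I_q^n(F)=I^n(F)$ and $N_a\cong\langle 1,-(1+4a)\rangle$.
\end{notn}

\begin{thm}\label{thm:fields}
Let $F$ be a field of characteristic different from $2$.
\begin{enumerate}
\item[$(i)$] A form of dimension less than $2^n$ whose class lies in $I^n(F)$ is hyperbolic.
\item[$(ii)$] The Galois symbol identifies $k_n(F)$ with $H^n_{\et}(F,\Z/2)$. There is a surjection $e_n\colon I^n(F)\to k_n(F)$ with kernel $I^{n+1}(F)$ which sends $\bigotimes_{i=1}^n\langle1,-x_i\rangle$ to $\{x_1,\ldots,x_n\}$.
\item[$(iii)$] If $F$ is finitely generated over $\Q$, there is a $c\ge1$ such that an element of $I^c(F)$ is zero as soon as all its signatures are zero.
\end{enumerate}
\end{thm}
\begin{proof}
Part $(i)$ is proved in \cite{AP}, and part $(ii)$ in \cite{Vo} and \cite{OVV}. In part $(iii)$ the field $F(\sqrt{-1})$ has finite cohomological $2$-dimension, so $I^c(F(\sqrt{-1}))=0$ for some $c$ by $(i)$ and $(ii)$. Then $I^c(F)$ is torsion-free by \cite[Corollary 35.27]{EKM}, and the claim follows from Pfister's local-global principle.
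\end{proof}

\begin{defn}\label{def:Sigma}
Let $A$ be a local domain whose fraction field $K$ has characteristic zero. For $n\ge1$, let $\Sigma_n(A)\subseteq k_n(K)$ be the subgroup generated by the symbols
\begin{equation}\label{eq:en_pfister}
\{1+4a,u_2,\ldots,u_n\}=e_n\big(\pi(a;u_2,\ldots,u_n)_K\big),
\end{equation}
where $a\in A$ and $1+4a,u_2,\ldots,u_n\in A^{\times}$.
\end{defn}

\begin{notn}
Let $C$ be a local $\F_2$-algebra. For a tuple $\mathbf u=(u_1,\ldots,u_r)$ of units, put $\dlog\mathbf u=\frac{du_1}{u_1}\wedge\cdots\wedge\frac{du_r}{u_r}\in\Omega^r_C$. Let $\tnu^r(C)$ be the quotient of $\Omega^r_C$ by the subgroup generated by the exact forms and the forms $(a^2-a)\dlog\mathbf u$ with $a\in C$. We set $\tnu^{-1}(C)=0$. If $C$ is a field or a local ring of a smooth $\F_2$-scheme, then the Artin--Schreier sequence for logarithmic forms identifies $\tnu^r(C)$ with $H^1_{\et}(C,\Omega^r_{\log})$.
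\end{notn}

The next result is proved in \cite{Ka1}.

\begin{thm}[Kato]\label{thm:kato}
Let $\kappa$ be a field of characteristic $2$. The rule $a\dlog\mathbf u\mapsto\pi(a;\mathbf u)$ defines an isomorphism $\tnu^{n-1}(\kappa)\to I_q^n(\kappa)/I_q^{n+1}(\kappa)$. \qed
\end{thm}

For the rest of this section, let $\OO$ be a complete discrete valuation ring with uniformiser $2$, fraction field $L$ and residue field $\kappa$. A bar denotes reduction modulo $2$. For $m\ge1$, let $U^m\subseteq k_n(L)$ be the subgroup generated by the symbols whose first entry lies in $1+2^m\OO$. We need the following case of the computation of this filtration in \cite{Ka2} and \cite[Sections 4 and 5]{BK}.

\begin{thm}[Kato, Bloch--Kato]\label{thm:BK}
The following rules, in which $a,a'\in\OO$ and $\mathbf u,\mathbf u'$ are tuples of units of $\OO$, define isomorphisms:
\begin{align*}
\rho_1\colon\ &\Omega^{n-1}_{\kappa}\to U^1/U^2, & \bar a\dlog\bar{\mathbf u}&\mapsto\{1+2a,\mathbf u\},\\
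\rho_2\colon\ &\tnu^{n-1}(\kappa)\oplus\tnu^{n-2}(\kappa)\to U^2, & (\bar a\dlog\bar{\mathbf u},0)&\mapsto\{1+4a,\mathbf u\},\\
 & & (0,\bar a'\dlog\bar{\mathbf u}')&\mapsto\{1+4a',\mathbf u',2\}.
\end{align*}
In particular, $\Sigma_n(\OO)$ is the image of the first summand under $\rho_2$. \qed
\end{thm}

\begin{cor}\label{cor:dvr}
Let $x\in W_q(\OO)$ and $n\ge1$. If $x_L\in I^n(L)$, then $e_n(x_L)\in\Sigma_n(\OO)$.
\end{cor}
\begin{proof}
The rank of $x$ is even, so there is a largest $m$ with $1\le m\le n$ and $x\in I_q^m(\OO)$. By Lemma \ref{lemma:henselian} and Theorem \ref{thm:kato}, the class $x$ is congruent modulo $I_q^{m+1}(\OO)$ to a sum of $m$-fold Pfister forms $\pi(a_j;\mathbf u_j)$. Put $\omega=\sum_j\bar a_j\dlog\bar{\mathbf u}_j\in\tnu^{m-1}(\kappa)$. Then
\[
e_m(x_L)=\rho_2(\omega,0)\in\Sigma_m(\OO)
\]
by \eqref{eq:en_pfister}. Suppose that $m<n$. Then $e_m(x_L)=0$, and hence $\omega=0$ by Theorem \ref{thm:BK}. By Theorem \ref{thm:kato} and Lemma \ref{lemma:henselian} we get $x\in I_q^{m+1}(\OO)$, a contradiction. So $m=n$.
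\end{proof}


\section{Purity and norms in Milnor $K$-theory}\label{section:purity}

For a local ring $C$, let $K^M_*(C)$ be the tensor algebra of $C^{\times}$ modulo the relations $u\otimes(1-u)$ with $u,1-u\in C^{\times}$. Let $\widehat K^M_*(C)$ be the improved Milnor $K$-theory of Gabber and Kerz. The following facts are part of \cite[Proposition 10 and Theorem 13]{Ke2}, which builds on \cite{Ke1}.

\begin{thm}[Kerz]\label{thm:kerz}
For every local ring $C$ the map $K_n^M(C)\to\widehat K^M_n(C)$ is surjective. There is an integer $M_n$, depending only on $n$, such that it is bijective whenever the residue field of $C$ has more than $M_n$ elements. If $C$ is regular, contains a field and has fraction field $F$, then the sequence
\[
0\to\widehat K_n^M(C)\to K_n^M(F)\to\bigoplus_{\mathrm{ht}(\pp)=1}K^M_{n-1}(\kappa(\pp))
\]
is exact. \qed
\end{thm}

\begin{cor}\label{cor:kerz}
Let $C$ be a regular local $\F_2$-algebra with fraction field $F$ whose residue field has more than $M_n$ elements. Then $K_n^M(C)/2\to k_n(F)$ is injective.
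\end{cor}
\begin{proof}
Milnor $K$-groups of fields of characteristic $2$ have no $2$-torsion by Izhboldin's theorem \cite{Iz}. So by Theorem \ref{thm:kerz} the map $K^M_n(C)\to K_n^M(F)$ is injective and its cokernel has no $2$-torsion.
\end{proof}

\begin{notn}\label{notn:A}
From now until the end of Section \ref{section:syntomic}, let $A$ be an essentially smooth local domain with maximal ideal $\mm$ and fraction field $K$, and let $n\ge1$. Suppose that $2\in\mm$. Then $\Ab=A/2A$ is a local ring of a smooth $\F_2$-scheme, so $2$ is a prime element of $A$. In this case we let $\kappa$ be the fraction field of $\Ab$, we let $\OO$ be the completion of the discrete valuation ring $A_{(2)}$, and we let $L$ be the fraction field of $\OO$.
\end{notn}

Let $H_{\Mot}$ denote motivic cohomology, defined by Bloch's cycle complex. Part $(i)$ of the next theorem is contained in \cite[Theorems 1.1 and 1.2]{Ge}; the case of the Bloch--Kato conjecture which it requires is proved in \cite{Vo}. Part $(ii)$ is contained in the main theorem of \cite{Lu}.

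\begin{thm}[Geisser, L\"uders]\label{thm:gersten}
The ring $A$ has the following properties.
\begin{enumerate}
\item[$(i)$] We have $H^{n+1}_{\Mot}(A,\Z(n))=0$, and the sequence
\[
0\to H^n_{\Mot}(A,\Z/2(n))\to k_n(K)\to\bigoplus_{\mathrm{ht}(\pp)=1}k_{n-1}(\kappa(\pp))
\]
is exact. Moreover $H^n_{\Mot}(A[1/2],\Z/2(n))\cong H^n_{\et}(A[1/2],\Z/2)$.
\item[$(ii)$] The sequence
\[
\widehat K^M_n(A)\to K_n^M(K)\to\bigoplus_{\mathrm{ht}(\pp)=1}K^M_{n-1}(\kappa(\pp))
\]
is exact. \qed
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:purity}
If $\alpha\in k_n(K)$ has residue zero at every height one prime of $A$, then $\alpha$ is a sum of symbols with entries in $A^{\times}$.
\end{cor}
\begin{proof}
By part $(i)$ of Theorem \ref{thm:gersten}, the class $\alpha$ comes from $H^n_{\Mot}(A,\Z/2(n))$, and this group is a quotient of $H^n_{\Mot}(A,\Z(n))$. Hence $\alpha$ lifts to an element of $H^n_{\Mot}(K,\Z(n))=K^M_n(K)$ all of whose residues at height one primes vanish. By part $(ii)$ this element comes from $\widehat K^M_n(A)$, and so from $K_n^M(A)$ by Theorem \ref{thm:kerz}.
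\end{proof}

We will enlarge the residue field by an extension of odd degree, as is done in \cite{Ke2}. To return to $A$ we must know that norms preserve the special shape of the first entry of a symbol. We prove this by turning the number $4$ into a variable.

\begin{prop}\label{prop:norm}
Assume that $2\in\mm$. Let $A'$ be a local ring which is finite \'etale over $A$, and let $K'$ be its fraction field. Then the norm $N\colon k_n(K')\to k_n(K)$ maps $\Sigma_n(A')$ into $\Sigma_n(A)$.
\end{prop}
\begin{proof}
Let $B$ be the localisation of $A[t]$ at the maximal ideal $(\mm,t)$. It is an essentially smooth local domain with fraction field $K(t)$. The ring $B'=B\otimes_AA'$ is finite \'etale over $B$ and its closed fibre is a field, so it is local. Let $a\in A'$ and $u_2,\ldots,u_n\in A'^{\times}$, and consider
\[
\beta=\{1+ta,u_2,\ldots,u_n\}\in k_n(K'(t)).
\]
All entries of $\beta$ are units of $B'$. The residue of a norm is the sum of the norms of the residues, so $N(\beta)\in k_n(K(t))$ has residue zero at every height one prime of $B$. By Corollary \ref{cor:purity} it is a sum of symbols with entries in $B^{\times}$. Since $B/tB=A$, we have $B^{\times}=A^{\times}\cdot(1+tB)$. Expanding the symbols gives
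\begin{equation}\label{eq:norm}
N(\beta)=\gamma+\sum_j\{1+tb_j,w_{j,2},\ldots,w_{j,n}\}
\end{equation}
with $\gamma\in k_n(K)$, $b_j\in B$ and $w_{j,i}\in B^{\times}$.

For $c\in\{0,4\}$, let $s_c$ be the specialisation map at $t=c$ with respect to the uniformiser $t-c$. It commutes with $N$, by the projection formula and the compatibility of norms with residues. As $c\in\mm$, evaluation at $t=c$ is a ring homomorphism $B\to A$. Applying $s_0$ to \eqref{eq:norm} gives $\gamma=N(s_0\beta)=0$. Applying $s_4$ now gives
\[
N\{1+4a,u_2,\ldots,u_n\}=\sum_j\{1+4b_j(4),w_{j,2}(4),\ldots,w_{j,n}(4)\}\in\Sigma_n(A).\qedhere
\]
\end{proof}


\section{Integral classes are sums of symbols}\label{section:symbols}

\begin{defn}\label{def:integral}
We say that $\alpha\in k_n(K)$ is {\it integral} if
\begin{enumerate}
\item[$(a)$] its residue is zero at every height one prime of $A$ which does not contain $2$, and
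\item[$(b)$] in the case $2\in\mm$, its image $\alpha_L\in k_n(L)$ lies in $\Sigma_n(\OO)$.
\end{enumerate}
\end{defn}

Condition $(b)$ implies that the residue at $2A$ is zero, but it is stronger than that. For example, $\{-1,-1\}$ is not integral for $A=\Z_{(2)}$. To make use of $(b)$ we carry out the symbol calculations of \cite[Section 4]{BK} over $A$ itself, rather than over its henselisation along $2$.

\begin{notn}
Assume that $2\in\mm$. For $m\ge1$, let $V^m_n\subseteq k_n(K)$ be the subgroup generated by the symbols $\{1+2^ma,v_2,\ldots,v_n\}$, where $a\in A$ and the $v_i$ lie in $A[1/2]^{\times}=A^{\times}\cdot2^{\Z}$. The image of $V_n^m$ in $k_n(L)$ lies in $U^m$. We have $\{2,2\}=\{2,-1\}=0$, so $V_n^m$ is generated by the symbols $\{1+2^ma,\mathbf u\}$ and $\{1+2^ma,\mathbf u',2\}$, where $\mathbf u$ and $\mathbf u'$ are tuples of units of $A$.
\end{notn}

\begin{lemma}\label{lemma:calculus}
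Assume that $2\in\mm$. Then
\begin{enumerate}
\item[$(i)$] $\{1+2^ia,1+2^jb\}\in V_2^{i+j}$ for all $a,b\in A$ and $i,j\ge1$,
\item[$(ii)$] $V^3_n\subseteq\Sigma_n(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $a\in\mm$, then $1+2^ia=(1+2^i)(1+2^ia')$, where $a'=(a-1)/(1+2^i)$ is a unit. So the group $1+2^iA$ is generated by the elements $1+2^ia$ with $a\in A^{\times}$, and in both parts we may assume that the first entry has this form.

For $(i)$, put $x=-2^ia$, $y=-2^jb$ and $z=x(1-y)\in A[1/2]^{\times}$. Then $1-z=(1-x)w$, where $w=1+xy/(1-x)\in1+2^{i+j}A$. Therefore
\[
0=\{1-z,z\}=\{1-x,x\}+\{1-x,1-y\}+\{w,z\},
\]
and so $\{1-x,1-y\}=\{w,z\}\in V_2^{i+j}$.

For $(ii)$ it is enough to show that $\{1+8a,2\}\in\Sigma_2(A)$. The relation $\{1+8a,-8a\}=0$ gives $\{1+8a,2\}=\{1+8a,-a\}$, which lies in $\Sigma_2(A)$.
\end{proof}

We recall the presentation of differential forms given in \cite[Lemma 4.2]{BK}. For a local ring $C$, the map
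\[
C\otimes_{\Z}(C^{\times})^{\otimes r}\to\Omega^r_C,\qquad a\otimes\mathbf u\mapsto a\dlog\mathbf u,
\]
is surjective, and its kernel is generated by elements of two types:
\begin{enumerate}
\item[(R1)] $a\otimes u_1\otimes\cdots\otimes u_r$, where $u_i=u_j$ for some $i\ne j$,
\item[(R2)] $\sum_ia_i\otimes a_i\otimes\mathbf u-\sum_ja'_j\otimes a'_j\otimes\mathbf u$, where the $a_i,a'_j$ are units with $\sum_i a_i=\sum_j a'_j$.
\end{enumerate}

\begin{lemma}\label{lemma:phi}
Assume that $2\in\mm$. The following rules define homomorphisms, the second one for $n\ge2$:
\begin{align*}
\phi_1\colon\ &\Omega^{n-1}_{\Ab}\to V_n^1/V_n^2, & \bar a\dlog\bar{\mathbf u}&\mapsto\{1+2a,\mathbf u\},\\
\phi_2\colon\ &\tnu^{n-2}(\Ab)\to V_n^2/V_n^3, & \bar a\dlog\bar{\mathbf u}&\mapsto\{1+4a,\mathbf u,2\}.
\end{align*}
\end{lemma}
\begin{proof}
For $m\ge1$ the rule $\bar a\mapsto1+2^ma$ is a homomorphism from $\Ab$ to the group $(1+2^mA)/(1+2^{m+1}A)$. Two lifts of a unit of $\Ab$ differ by a factor in $1+2A$. So by part $(i)$ of Lemma \ref{lemma:calculus} both rules are independent of the lifts, and they define homomorphisms on $\Ab\otimes(\Ab^{\times})^{\otimes r}$ for $r=n-1$ and $r=n-2$, respectively. They kill the elements (R1) by the same lemma, since $\{u,u\}=\{-1,u\}$ and $-1\in1+2A$.

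Now let $a\in A^{\times}$. The relation $\{1+2a,-2a\}=0$ gives $\{1+2a,a\}=\{1+2a,-2\}$. Modulo $V_2^2$ the right-hand side is an additive function of $\bar a\in\Ab$. Hence the first rule kills the elements (R2), and $\phi_1$ is well defined.

In the same way $\{1+4a,a\}=\{1+4a,-4\}=\{1+4a,-1\}$, and this lies in $V_2^3$. Hence the second rule kills each element $\bar a\otimes\bar a\otimes\bar{\mathbf u}$. So it factors through $\Omega^{n-2}_{\Ab}$ and vanishes on the forms $d\bar a\wedge\dlog\bar{\mathbf u}$ with $\bar a$ a unit. These generate the group of exact forms, because a local ring is additively generated by its units. Finally, $1+4(a^2-a)=(1-2a)^2$ for every $a\in A$, so the rule factors through $\tnu^{n-2}(\Ab)$.
\end{proof}

The last ingredient is a case of the Gersten conjecture for logarithmic Hodge--Witt sheaves \cite{GS}.

\begin{thm}[Gros--Suwa]\label{thm:gros-suwa}
If $C$ is a local ring of a smooth $\F_2$-scheme and $F$ is its fraction field, then $\tnu^r(C)\to\tnu^r(F)$ is injective for every $r$. \qed
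\end{thm}

We can now prove Theorem \ref{thm:symbols_intro}, in the following form.

\begin{thm}\label{thm:symbols}
The group of integral elements of $k_n(K)$ is $\Sigma_n(A)$.
\end{thm}
\begin{proof}
The generators of $\Sigma_n(A)$ are clearly integral. Conversely, let $\alpha$ be integral. If $2\in A^{\times}$, then every unit has the form $1+4a$, and $\alpha\in\Sigma_n(A)$ by Corollary \ref{cor:purity}. So we assume that $2\in\mm$.

Suppose first that the residue field of $A$ has more than $M_n$ elements. The residues of $\alpha$ vanish at all height one primes, including $2A$. By Corollary \ref{cor:purity} it is the image of some $\widetilde\alpha\in K_n^M(A)/2$. The image of $\widetilde\alpha$ in $k_n(\kappa)$ is the specialisation of $\alpha_L$. This is zero, since $\alpha_L\in\Sigma_n(\OO)$ and $1+4a$ reduces to $1$. By Corollary \ref{cor:kerz} the image of $\widetilde\alpha$ in $K_n^M(\Ab)/2$ is zero. The map $A^{\times}\to\Ab^{\times}$ is surjective with kernel $1+2A$, and every Steinberg relation over $\Ab$ lifts to one over $A$. So the kernel of $K^M_n(A)/2\to K_n^M(\Ab)/2$ is generated by the symbols with an entry in $1+2A$. Hence we can write
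\[
\alpha=\sum_j\{1+2a_j,\mathbf u_j\}
\]
with $a_j\in A$ and tuples $\mathbf u_j$ of units of $A$.

Put $\omega=\sum_j\bar a_j\dlog\bar{\mathbf u}_j\in\Omega^{n-1}_{\Ab}$, and let $\omega_{\kappa}$ be its image in $\Omega^{n-1}_{\kappa}$. Then $\rho_1(\omega_{\kappa})$ is the class of $\alpha_L$ in $U^1/U^2$, which is zero. So $\omega_{\kappa}=0$ by Theorem \ref{thm:BK}. As $\Omega^{n-1}_{\Ab}$ is a free module over the domain $\Ab$, we get $\omega=0$. The class of $\alpha$ in $V^1_n/V^2_n$ is $\phi_1(\omega)$, and therefore $\alpha\in V_n^2$.

If $n=1$, then $V_1^2=\Sigma_1(A)$ and we are done. If $n\ge2$, we can write
\[
\alpha=\alpha'+\sum_j\{1+4a'_j,\mathbf u'_j,2\}
\]
with $\alpha'\in\Sigma_n(A)$, $a_j'\in A$ and tuples $\mathbf u'_j$ of units of $A$. Put $\omega'=\sum_j\bar a'_j\dlog\bar{\mathbf u}'_j\in\tnu^{n-2}(\Ab)$. Then $\rho_2(0,\omega'_{\kappa})=\alpha_L-\alpha'_L$ lies in $\Sigma_n(\OO)$, which is the image of the first summand. So $\omega'_{\kappa}=0$ by Theorem \ref{thm:BK}, and $\omega'=0$ by Theorem \ref{thm:gros-suwa}. The class of $\alpha-\alpha'$ in $V_n^2/V_n^3$ is $\phi_2(\omega')$, so $\alpha-\alpha'\in V^3_n$. By part $(ii)$ of Lemma \ref{lemma:calculus} we conclude that $\alpha\in\Sigma_n(A)$.

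It remains to treat a finite residue field with at most $M_n$ elements. Choose a monic polynomial $f\in A[x]$ of odd degree greater than $M_n$ which is irreducible modulo $\mm$. Then $A'=A[x]/(f)$ is finite \'etale over $A$. It is an essentially smooth local domain whose residue field has more than $M_n$ elements. Let $K'$ be its fraction field. Every height one prime of $A'$ lies over a height one prime of $A$, and the completion of $A'_{(2)}$ contains $\OO$. So $\alpha_{K'}$ is integral for $A'$, and $\alpha_{K'}\in\Sigma_n(A')$ by the case already treated. Since $[K':K]$ is odd, we have $\alpha=N(\alpha_{K'})$, and this lies in $\Sigma_n(A)$ by Proposition \ref{prop:norm}.
\end{proof}


\section{The Witt group of an essentially smooth local ring}\label{section:witt}

By Corollary \ref{cor:injective} we may regard $W_q(A)$ as a subgroup of $W(K)$. For $n\ge1$ we put $F^n=W_q(A)\cap I^n(K)$. Clearly $I_q^n(A)\subseteq F^n$.

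\begin{lemma}\label{lemma:approximation}
The map $e_n$ induces an isomorphism $F^n/F^{n+1}\to\Sigma_n(A)$, and $F^n/F^{n+1}$ is generated by the $n$-fold Pfister forms over $A$.
\end{lemma}
\begin{proof}
The kernel of $e_n\colon F^n\to k_n(K)$ is $F^{n+1}$ by Theorem \ref{thm:fields}. By \eqref{eq:en_pfister} and Theorem \ref{thm:symbols}, it is enough to show that $e_n(x)$ is integral for every $x\in F^n$.

Let $\pp$ be a height one prime which does not contain $2$. Over $A_{\pp}$ the class $x$ is represented by a diagonal form with unit entries, so its second residue in $W(\kappa(\pp))$ is zero. The residue of $e_n(x)$ is obtained by applying $e_{n-1}$ to this second residue \cite[Section 5]{Mi}. So condition $(a)$ of Definition \ref{def:integral} holds. Condition $(b)$ holds by Corollary \ref{cor:dvr}.
\end{proof}

If $K$ has no orderings, then $F^m=0$ for large $m$, and Lemma \ref{lemma:approximation} already gives $F^n=I_q^n(A)$. In general we also have to account for the signatures.

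\begin{thm}\label{thm:strict}
We have $F^n=I_q^n(A)$ for every $n\ge1$.
\end{thm}
\begin{proof}
Lemma \ref{lemma:approximation} gives $F^m=I_q^m(A)+F^{m+1}$ for every $m\ge1$, and hence $F^n=I_q^n(A)+F^m$ for every $m\ge n$. So it suffices to find one $m\ge n$ with $F^m\subseteq I_q^n(A)$.

Let $c$ be as in part $(iii)$ of Theorem \ref{thm:fields} for the field $K$, let $t$ be as in Proposition \ref{prop:signatures}, and put $m=n+c+t$. Let $x\in F^m$. Its signature is a locally constant function on the real spectrum $\Sper(A)$, and its value at every ordering of $K$ is divisible by $2^m$. Let $f=\lfloor2^{-m}\sign(x)\rfloor$. By Proposition \ref{prop:signatures} there is a $y\in I_q^1(A)$ with $\sign(y)=2^tf$. Put
\[
z=2^{n+c}y=\langle1,1\rangle^{\otimes(n+c)}\otimes y\in I_q^{n+c+1}(A).
\]
Then $x-z$ lies in $I^c(K)$ and has signature zero at every ordering of $K$. Therefore $x=z\in I_q^n(A)$.
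\end{proof}


\section{The syntomic cohomology of an essentially smooth local ring}\label{section:syntomic}

We first list the properties of syntomic cohomology which we use. Parts $(i)$ and $(ii)$ below belong to the basic theory in \cite[Sections 7 and 8]{BL}. Part $(iii)$ is the rigidity theorem of Antieau--Mathew--Morrow--Nikolaus \cite[Theorem 5.2]{AMMN}. That theorem concerns the $2$-adically completed theory. The difference between the two theories is the \'etale cohomology of the extension by zero of $\mu_2^{\otimes r}$ from $\Spec(R[1/2])$, see \cite[Section 8.4]{BL}, and this is invariant for henselian pairs by Gabber's theorem \cite{Ga}. Part $(iv)$ is the comparison by Bhatt--Mathew \cite[Theorem 1.8]{BM} with the \'etale Tate twists of \cite{Ge} and \cite{Sa}.

\begin{thm}\label{thm:syntomic}
Let $r\ge0$.
\begin{enumerate}
\item[$(i)$] The functors $R\mapsto H^i(R,\Z/2(r))$ commute with filtered colimits.
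\item[$(ii)$] We have $H^i(R,\Z/2(r))=H^i_{\et}(R,\mu_2^{\otimes r})$ if $2\in R^{\times}$, and $H^i(R,\Z/2(r))=H^{i-r}_{\et}(R,\Omega^r_{\log})$ if $R$ is a field of characteristic $2$. These identifications respect products.
\item[$(iii)$] If $(P,J)$ is a henselian pair, then $H^i(P,\Z/2(r))\to H^i(P/J,\Z/2(r))$ is bijective for $i>r$.
\item[$(iv)$] Let $j$ and $i$ be the inclusions of $\Spec(A[1/2])$ and $\Spec(A/2A)$ into $\Spec(A)$. On the \'etale site of $\Spec(A)$ there is a distinguished triangle
\[
\Z/2(r)\to\tau_{\le r}Rj_*\mu_2^{\otimes r}\to i_*\Omega^{r-1}_{\log}[-r],
\]
whose second map sends $\{2,\mathbf u\}$ to $\dlog\bar{\mathbf u}$ for every tuple $\mathbf u$ of units. \qed
\end{enumerate}
\end{thm}

\begin{lemma}\label{lemma:generic_fibre}
The map $H^n_{\et}(A[1/2],\Z/2)\to H^n_{\et}(K,\Z/2)$ is injective.
\end{lemma}
\begin{proof}
If $2\in A^{\times}$, this follows at once from part $(i)$ of Theorem \ref{thm:gersten}. Otherwise consider the localisation sequence \cite{Le}
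\[
H^n_{\Mot}(A,\Z/2(n))\to H^n_{\Mot}(A[1/2],\Z/2(n))\to H^{n-1}_{\Mot}(\Ab,\Z/2(n-1)),
\]
whose middle term is $H^n_{\et}(A[1/2],\Z/2)$. Let $\alpha$ be an element of this group with $\alpha_K=0$. The last term injects into $k_{n-1}(\kappa)$ by the Gersten conjecture for motivic cohomology over a field \cite[Section 10]{Bl}. The image of $\alpha$ in $k_{n-1}(\kappa)$ is the residue of $\alpha_K$, which is zero. So $\alpha$ comes from the first term. That term injects into $k_n(K)$ by Theorem \ref{thm:gersten}, and hence $\alpha=0$.
\end{proof}

\begin{thm}\label{thm:cohomology}
Restriction to $K$ is an isomorphism $H^n(A,\Z/2(n-1))\to\Sigma_n(A)$. It sends $[a;\mathbf u]$ to $\{1+4a,\mathbf u\}$.
\end{thm}
\begin{proof}
We identify $H^n(K,\Z/2(n-1))=H^n_{\et}(K,\Z/2)$ with $k_n(K)$. The polynomial $x^2+x-a$ has discriminant $1+4a$. This gives the second assertion, and it shows that the image contains $\Sigma_n(A)$.

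Next we prove injectivity. By Lemma \ref{lemma:generic_fibre} it is enough to show that restriction to $A[1/2]$ is injective, so we may assume that $2\in\mm$. Put $r=n-1$. Part $(iv)$ of Theorem \ref{thm:syntomic} gives an exact sequence
\[
H^r_{\et}(A[1/2],\mu_2^{\otimes r})\to H^0_{\et}(\Ab,\Omega^{r-1}_{\log})\to H^{n}(A,\Z/2(r))\to H^{n}_{\et}(A,\tau_{\le r}Rj_*\mu_2^{\otimes r}).
\]
The second group is zero for $r=0$. For $r\ge1$ it is generated by the forms $\dlog\bar{\mathbf u}$, since $\Ab$ is local \cite[Theorem 1.2]{Mo}. Hence the first map is surjective and the last map is injective. The last group injects into $H^n_{\et}(A[1/2],\mu_2^{\otimes r})$, because $\tau_{>r}Rj_*\mu_2^{\otimes r}$ has no hypercohomology in degree $r$. This proves injectivity.

By Theorem \ref{thm:symbols} it remains to show that $\alpha_K$ is integral for every $\alpha\in H^n(A,\Z/2(n-1))$. If $\pp$ is a height one prime not containing $2$, then $\alpha_K$ comes from $H^n_{\et}(A_{\pp},\Z/2)$, so its residue at $\pp$ is zero. If $2\in\mm$, then parts $(ii)$ and $(iii)$ of Theorem \ref{thm:syntomic} give
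\[
H^n(\OO,\Z/2(n-1))\cong H^1_{\et}(\kappa,\Omega^{n-1}_{\log})=\tnu^{n-1}(\kappa).
\]
Under this isomorphism $[a;\mathbf u]$ corresponds to $\bar a\dlog\bar{\mathbf u}$, so the classes $[a;\mathbf u]$ generate the group on the left. As $\alpha_L$ comes from this group, it lies in $\Sigma_n(\OO)$.
\end{proof}


\section{Proof of the main results}\label{section:main}

Let $R$ be a connected semilocal ring. Choose a henselian pair $(P,J)$ and a directed family of essentially smooth subrings $A\subseteq P$ as in Lemma \ref{lemma:presentation}, all of them local if $R$ is local. In this section $K$ denotes the fraction field of $P$. It is the directed union of the fraction fields of the rings $A$. The functors $W_q$ and $I_q^n$ commute with filtered colimits of rings.

\begin{proof}[Proof of Theorem \ref{thm:milnor}]
Let $R$ be local. By Lemma \ref{lemma:approximation} and Theorems \ref{thm:strict} and \ref{thm:cohomology}, for each $A$ there are isomorphisms
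\[
I_q^n(A)/I_q^{n+1}(A)\xrightarrow{\ \cong\ }\Sigma_n(A)\xleftarrow{\ \cong\ }H^n(A,\Z/2(n-1)).
\]
They match $\pi(a;\mathbf u)$ with $[a;\mathbf u]$, and these elements generate the groups. In particular, the resulting isomorphisms between the outer groups are compatible with the inclusions among the rings $A$. Passing to the colimit with part $(i)$ of Theorem \ref{thm:syntomic}, we get the theorem for $P$.

By Lemma \ref{lemma:henselian} and part $(iii)$ of Theorem \ref{thm:syntomic}, reduction modulo $J$ is an isomorphism on both sides. It sends $\pi(a;\mathbf u)$ and $[a;\mathbf u]$ to the corresponding elements for $R$, and every admissible tuple $(a;\mathbf u)$ over $R$ lifts to $P$. So the theorem holds for $R$. Uniqueness follows because the Pfister forms generate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
Let $\iota$ be the composite
\[
W_q(R)\cong W_q(P)\to W(K).
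\]
By Lemma \ref{lemma:henselian} and Corollary \ref{cor:injective} it is injective and maps $I^n_q(R)$ into $I^n(K)$. Now let $R$ be local, and let $x\in W_q(P)$ satisfy $x_K\in I^n(K)$. For a sufficiently large $A$, the class $x$ comes from an element of $W_q(A)$ whose image in the Witt ring of the fraction field of $A$ lies in the $n$-th power of the fundamental ideal. This element lies in $I^n_q(A)$ by Theorem \ref{thm:strict}, so $x\in I_q^n(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hauptsatz}]
A semilocal ring is a finite product of connected ones, so we may assume that $R$ is connected. Let $q$ be a quadratic space of rank less than $2^n$ with class in $I^n_q(R)$. By Lemma \ref{lemma:henselian} it lifts to a quadratic space $\widetilde q$ over $P$ of the same rank, and the class of $\widetilde q$ lies in $I_q^n(P)$. Then $\widetilde q_K$ is hyperbolic by part $(i)$ of Theorem \ref{thm:fields}. Hence $\widetilde q$ is hyperbolic by Corollary \ref{cor:injective}, and so is $q$. The last assertion follows, since every element of $W_q(R)$ is the class of a quadratic space.
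\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brauer}]
The Picard group of a local ring is trivial, so the Kummer sequence identifies $H^2(R,\Z/2(1))=H^2_{\mathrm{fppf}}(R,\mu_2)$ with the $2$-torsion subgroup of $H^2_{\et}(R,\mathbb G_m)$. Under this identification $[a;u]$ is the class of the quaternion algebra with generators $x,y$ and relations
\[
x^2+x=a,\qquad y^2=u,\qquad yx=-(1+x)y.
\]
By Theorem \ref{thm:milnor} these classes generate the group. In particular, it lies in $\Br(R)$ and is the $2$-torsion subgroup of $\Br(R)$. The required isomorphism is $e_2$.
\end{proof}


\appendix

\section{Signatures over local rings}\label{app:signatures}

Here we prove the statement on signatures used in Theorem \ref{thm:strict}. It is a version for local rings, with a uniform exponent, of Mah\'e's theorem on the cokernel of the signature \cite{Mah}. We refer to \cite[Chapters 4 and 7]{BCR} for the real spectrum. For elements $f_i$ of a ring $A$, we write $\{f_1,\ldots,f_k>0\}$ for the basic open subset of $\Sper(A)$ on which all $f_i$ are positive. If the $f_i$ are units, this set is also closed.

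\begin{lemma}\label{lemma:units}
Let $A$ be a local ring, let $Z\subseteq\Sper(A)$ be closed, and let $f\in A$ be positive on $Z$. Then there is a $g\in A^{\times}$ with $Z\subseteq\{g>0\}\subseteq\{f>0\}$.
\end{lemma}
\begin{proof}
Let $\xi\in Z$, and let $T\subset A$ be the cone of elements which are non-negative at $\xi$. The set of points at which all elements of $T$ are non-negative is the closure of $\xi$, and $f$ is positive there. By the abstract Positivstellensatz \cite[Proposition 4.4.1]{BCR} there are $b,b'\in T$ with $bf=1+b'$. Hence $(1+b^2)f\ge2bf>1$ at $\xi$.

As $Z$ is quasi-compact, it is covered by finitely many open sets $\{(1+b_i^2)f-1>0\}$. Put $h=1+\sum_ib_i^2$. Then $hf>1$ on $Z$. Both $hf-1$ and $2hf-1$ are positive on $Z$, and both are negative wherever $f\le0$. Since $(2hf-1)-2(hf-1)=1$ and $A$ is local, one of them is a unit.
\end{proof}

The theorem of Br\"ocker and Scheiderer bounds the number of inequalities needed to describe a basic open set by the stability indices of the residue fields, see \cite{Sch} and \cite[Chapter 7]{Mar}. A field of transcendence degree $d$ over $\Q$ has stability index at most $d+1$. So we have the following statement.

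\begin{thm}[Br\"ocker--Scheiderer]\label{thm:stability}
Let $A$ be a localisation of a finitely generated ring. There is an $s\ge1$ such that every basic open subset of $\Sper(A)$ has the form $\{f_1,\ldots,f_s>0\}$. \qed
\end{thm}

\begin{prop}\label{prop:signatures}
Let $A$ be an essentially smooth local domain. There is a $t\ge0$ such that for every locally constant function $f\colon\Sper(A)\to\Z$ there is a $y\in I_q^1(A)$ with $\sign(y)=2^tf$.
\end{prop}
\begin{proof}
Call a set {\it special} if it has the form $\{g_1,\ldots,g_k>0\}$ with units $g_i$. Let $C\subseteq\Sper(A)$ be open and closed, and let $\xi\in C$. The closure $Z$ of $\xi$ lies in $C$, and all points of $Z$ specialise to a single closed point. Choose a basic open neighbourhood $\{f_1,\ldots,f_k>0\}\subseteq C$ of this closed point. It contains $Z$. Applying Lemma \ref{lemma:units} to each $f_i$, we get a special neighbourhood of $\xi$ contained in $C$. By quasi-compactness $C$ is a finite union of special sets. Special sets are closed under finite intersections, so by inclusion and exclusion their characteristic functions generate the group of locally constant functions.

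It is therefore enough to treat the characteristic function of a special set $D$. Let $s$ be as in Theorem \ref{thm:stability} and write $D=\{f_1,\ldots,f_s>0\}$. As $D$ is closed, Lemma \ref{lemma:units} gives units $g_i$ with $D\subseteq\{g_i>0\}\subseteq\{f_i>0\}$. Hence $D=\{g_1,\ldots,g_s>0\}$. The root lattice $E_8$ is a positive definite quadratic space of rank $8$ over $\Z$. The space
\[
\langle1,g_1\rangle\otimes\cdots\otimes\langle1,g_s\rangle\otimes E_8
\]
has signature $2^{s+3}$ on $D$ and signature zero elsewhere. So we can take $t=s+3$.
\end{proof}


\end{document}
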